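\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Ha}{Ha}

\begin{document}

\title[The Deuring--Igusa formula for Calabi--Yau families]{The Deuring--Igusa Formula for Hypergeometric Calabi--Yau Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Igusa proved that the Hasse invariant of the Legendre family has simple zeros, and so recovered Deuring's count of supersingular elliptic curves. We prove an asymptotic form of this result in every rank. With one family of exceptions, coming from Clausen's identity, a truncated hypergeometric series of order $d$ with lower parameters $1$ has $O(p^{1-1/d})$ multiple zeros over $\Fbar$. In particular, the Hasse invariant vanishes at $p+O(p^{3/4})$ members of the Dwork pencil of quintics. More generally, we count the non-ordinary fibres, with a power saving, in every semistable one-parameter family with full symplectic monodromy. Both results follow from a bound for unlikely intersections with solutions of a differential equation modulo $p$.
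\end{abstract}

\maketitle

\section{Introduction}
For an odd prime $p$, the curve $y^2=x(x-1)(x-t)$ over $\Fbar$ is supersingular exactly when $t$ is a zero of
\begin{equation*}
\sum_{j=0}^{(p-1)/2}\binom{(p-1)/2}{j}^2t^j .
\end{equation*}
Igusa \cite{Ig} observed that this polynomial satisfies a differential equation of order two, and therefore has simple zeros. The number of supersingular fibres is thus its degree, which gives Deuring's formula \cite{De}.

For rational numbers $\alpha=(\alpha_1,\dots,\alpha_d)$ in $(0,1)$ and a prime $p$ not dividing their denominators, put
\begin{equation*}
F_p(\alpha;t):=\sum_{j=0}^{p-1}\frac{(\alpha_1)_j\cdots(\alpha_d)_j}{j!^d}\,t^j\ \in\mathbb{F}_p[t],
\end{equation*}
where $(a)_j=a(a+1)\cdots(a+j-1)$. Its degree is the smallest of the least non-negative residues of the $-\alpha_i$ modulo $p$. Igusa's polynomial is the case $\alpha=(\frac12,\frac12)$.

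Rodriguez-Villegas \cite{RV} studied 22 choices of $\alpha$ for which $F_p$ is the Hasse invariant of a family of Calabi--Yau manifolds of dimension $D=d-1$. He conjectured supercongruences for the truncated sums at $t=1$. For threefolds these were proved in one case by Kilbourn \cite{Ki}, for the quintic by McCarthy \cite{Mc}, and in all cases by Long, Tu, Yui and Zudilin \cite{LTYZ}. Here we consider all fibres of such a family and ask Deuring's question: at how many does the Hasse invariant vanish?

When $D=1$, Igusa's argument shows that every zero $t\neq1$ is simple. When $D=2$ we have $\alpha=(\frac12,a,1-a)$, and Clausen's identity makes every such zero double.

When $D=3$ the differential equation has order four, and Igusa's argument shows only that multiplicities are at most three. This leaves the count undetermined by a factor of three. Multiple zeros do occur. For one of the 14 families of threefolds,
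\begin{equation}\label{for_Example}
F_{17}\left(\tfrac16,\tfrac14,\tfrac34,\tfrac56;t\right)=1+t+13t^2=\left(1+\tfrac t2\right)^2 .
\end{equation}
Our first result is that they are rare.

\begin{theorem}\label{thm_Main}
Let $d\geq2$, and suppose that $\alpha$ is not a permutation of a triple $(\frac12,a,1-a)$. Then $F_p(\alpha;t)$ has $O_\alpha(p^{1-1/d})$ multiple zeros in $\Fbar$. If the multiset $\alpha$ is also stable under $a\mapsto 1-a$, then the number of distinct zeros is
\begin{equation*}
\deg F_p(\alpha;t)+O_\alpha\bigl(p^{1-1/d}\bigr).
\end{equation*}
\end{theorem}

For each of the 14 families of threefolds this number is $p\min_i\alpha_i+O(p^{3/4})$. The Hasse invariant of the quintic
\begin{equation*}
x_0^5+x_1^5+x_2^5+x_3^5+x_4^5=5\psi\,x_0x_1x_2x_3x_4
\end{equation*}
is $\psi^{p-1}F_p(\frac15,\frac25,\frac35,\frac45;\psi^{-5})$, so it vanishes for $p+O(p^{3/4})$ values $\psi\in\Fbar$.

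The phenomenon is not special to hypergeometric families, nor to the first slope of Frobenius. Let $C$ be a smooth projective geometrically connected curve over a number field $K$. Let $f:\mathcal{X}\to C$ be a projective semistable family with geometrically connected fibres of odd dimension $n$. Let $\mathcal{V}$ be its logarithmic de Rham bundle in degree $n$, of rank $2g>0$, with Hodge filtration $\Fil^\bullet$. Put
\begin{equation*}
\lambda_i:=\det(\mathcal{V}/\Fil^i)^{-1}\qquad\text{and}\qquad I:=\left\{1\leq i\leq\tfrac{n+1}{2}:\Fil^{i-1}\neq\Fil^i\right\}.
\end{equation*}
Modulo a large prime there are Hasse invariants $\Ha_i\in H^0(C,\lambda_i^{p-1})$, recalled in Section 2. We call a smooth fibre \emph{ordinary} if the Newton and Hodge polygons of its middle cohomology agree. This happens exactly when no $\Ha_i$ with $i\in I$ vanishes there.

\begin{theorem}\label{thm_Geom}
Suppose that the monodromy of $\mathcal{V}$ is Zariski dense in $\mathrm{Sp}_{2g}$, and let $\delta=1/(g^2+1)$. Modulo any prime of $K$ of sufficiently large residue characteristic $p$, the number of non-ordinary smooth fibres over $\Fbar$ is
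\begin{equation*}
p\sum_{i\in I}\deg\lambda_i+O_f\bigl(p^{1-\delta}\bigr).
\end{equation*}
At all but $O_f(p^{1-\delta})$ of these fibres, exactly one $\Ha_i$ with $i\in I$ vanishes, and its zero is simple.
\end{theorem}

For Calabi--Yau threefolds with $h^{2,1}=1$ this determines the asymptotic distribution of Newton polygons (Corollary \ref{cor_CY}).

The closest earlier work on multiplicities is that of Ogus \cite{Og}, who related the order of vanishing of the Hasse invariant of a Calabi--Yau family to the relative position of the Hodge and conjugate filtrations; see also van der Geer and Katsura \cite{GK}. Exact counts are available when the differential equations have order two, as in the recent work of Bogo and Li \cite{BL}. We know of no earlier asymptotic count for the quintic.

Our proof uses Stepanov's method \cite{St}. Heath-Brown \cite{HB} applied this method to the truncated logarithm by way of its differential equation, and Ghosh and Ward \cite{GW} treated zeros in $\mathbb{F}_p$ of other truncated series. Corvaja and Zannier \cite{CZ} bounded intersections of codimension two in a torus in characteristic $p$. The main difficulty is to show that the auxiliary function is not identically zero. For this we adapt Nesterenko's device of a polynomial of minimal degree \cite{Ne}. We then exclude invariant subvarieties by means of the $p$-curvature, in the spirit of Katz \cite{Ka3}.

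We note two limitations. The error terms cannot be removed, by (\ref{for_Example}), but we do not claim that their exponents are optimal. Also, our results concern all fibres at a given prime. They do not show that a given fibre is ordinary at infinitely many primes, a question recently answered for Ramanujan's $\Delta$ by Wang, Yi and Zhang \cite{WYZ}.

Section 2 collects facts about connections, degrees and Hasse invariants. The non-vanishing theorem is proved in Section 3. Section 4 gives a general bound for unlikely intersections and deduces Theorem \ref{thm_Geom}. Theorem \ref{thm_Main} is proved in Section 5.

\section{Preliminaries}
Objects defined over $K$ are spread out over a localisation of its ring of integers. We reduce them at a prime above $p$, extend scalars to $k:=\Fbar$, and keep the same names. We write $L:=k(C)$. The prime $p$ is always sufficiently large. Thresholds and implied constants depend only on the objects fixed in characteristic zero, unless stated otherwise. We enlarge $K$ when convenient.

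\subsection{Connections modulo $p$}
Fix a non-constant $t\in K(C)$ and let $\partial=d/dt$. The \emph{height} of a non-zero $w\in L^n$ is
\begin{equation*}
h(w):=-\sum_{x\in C(k)}\ord_x w,\qquad\text{where }\ord_xw:=\min_i\ord_xw_i .
\end{equation*}
It is the degree of the map $[w]:C\to\PP^{n-1}$. The height of a subspace is that of its Pl\"ucker vector, and it equals the height of its annihilator.

Consider a connection $\nabla=\partial-B$ with $B\in M_n(K(C))$. A subspace is \emph{horizontal} if $\nabla$ preserves it. We call $\nabla$ \emph{quasi-unipotent} if it has regular singularities and rational exponents. It then extends to a logarithmic connection on a vector bundle on $C$ whose residues have rational eigenvalues. We call $\nabla$ \emph{irreducible} if its monodromy representation is.

\begin{lemma}\label{lem_Gap}
Let $\nabla$ be quasi-unipotent and irreducible. There is $c>0$ such that every horizontal subspace $0\neq W\subsetneq L^n$ has $h(W)\geq cp$.
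\end{lemma}

\begin{proof}
Let $\mathcal{E}$ be a bundle as above. The saturation of $W$ is a subbundle $\mathcal{W}\subset\mathcal{E}$, stable under the logarithmic connection, with $\deg\mathcal{W}=-h(W)+O(1)$. By the residue theorem, $-\deg\mathcal{W}$ equals in $k$ the sum of the traces of the residues on $\mathcal{W}$. The eigenvalues of these residues are reductions of exponents of $\mathcal{E}$. So if $b$ is a common denominator of the exponents, then
\begin{equation*}
b\deg\mathcal{W}\equiv e\pmod p
\end{equation*}
for an integer $e=O(1)$. If $h(W)<p/2b$, this congruence is an equality, and $\deg\mathcal{W}=O(1)$.

Horizontal subsheaves of $\mathcal{E}$ of bounded degree and of rank strictly between $0$ and $n$ are parametrised by a closed subscheme of a finite union of Quot schemes. By irreducibility this scheme has no point in characteristic zero. Hence it has none in large characteristic.
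\end{proof}

The next lemma is Igusa's argument in general form.

\begin{lemma}\label{lem_Order}
Let $\nabla$ be irreducible and let $\ell$ be a non-zero linear form on $K(C)^n$. If $Lw\subset L^n$ is a horizontal line, then $\ell(w)\neq0$, and $\ord_x\ell(w)-\ord_xw=O(1)$ uniformly in $x\in C(k)$.
\end{lemma}

\begin{proof}
Scale $w$ so that $\ord_xw=0$, and write $\nabla w=aw$. A coordinate of $w$ which is a unit at $x$ shows that $\ord_xa\geq-O(1)$. Let $\ell_j=\nabla^j\ell$, for the dual connection. By irreducibility $\ell_0,\dots,\ell_{n-1}$ are independent over $K(C)$, and they remain so modulo $p$. Thus $\min_{j<n}\ord_x\ell_j(w)\leq O(1)$. On the other hand,
\begin{equation*}
\ell_{j+1}(w)=\partial(\ell_j(w))-a\,\ell_j(w),
\end{equation*}
so $\ord_x\ell_j(w)\geq\ord_x\ell(w)-O(1)$ for $j<n$. This bounds $\ord_x\ell(w)$ from above. The lower bound is clear.
\end{proof}

Now let $G$ be a split semisimple group with Lie algebra $\g$, and let $A\in\g(K(C))$. Every representation of $G$ carries the connection $\nabla=\partial-A$. We have $\partial^p=0$ on $L$. By Jacobson's formula there is therefore an element $\Psi\in\g(L)$, the \emph{$p$-curvature}, which acts as $\nabla^p$ in every representation of $G_k$.

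\subsection{Degrees and Hilbert functions}
We need two standard inequalities over $k$. The first is due to Chardin \cite{Ch}.

\begin{prop}\label{prop_Hilbert}
Vanishing on an integral projective variety $V$ of dimension $e$ imposes at most $\binom{N+e}{e}\deg V\leq(N+1)^e\deg V$ linear conditions on forms of degree $N$.
\end{prop}

\begin{prop}\label{prop_Bezout}
Let $Z$ be a smooth irreducible projective variety. Let $V$ be an irreducible component, of codimension $r$, of a subscheme of $Z$ cut out by forms of degree $N$. If this subscheme has length $\mu$ at the generic point of $V$, then $\mu\deg V\leq N^r\deg Z$.
\end{prop}

\begin{proof}
Any $r$ general linear combinations of the forms give a system of parameters in the regular local ring $\mathcal{O}_{Z,V}$. Their intersection multiplicity along $V$ is their colength, which is at least $\mu$. Now apply the refined B\'ezout theorem \cite[\S12.3]{Fu}.
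\end{proof}

\subsection{Hasse invariants}
Let $f$ and $\mathcal{V}$ be as in Section 1. We use the following facts about their reductions; see \cite{Ka1}, \cite{Ka2}, and \cite{Il} for the extension over semistable fibres.

The bundle $\mathcal{V}$ has an increasing \emph{conjugate filtration} by horizontal subbundles $\Con_i$, with $\Con_0=0$. The quotient $\Con_{i+1}/\Con_i$ is the pullback of $\Fil^i/\Fil^{i+1}$ by the absolute Frobenius of $C$. Over the smooth locus, cup product gives $\Con_i^\perp=\Con_{n+1-i}$ and $(\Fil^i)^\perp=\Fil^{n+1-i}$. On graded pieces, the $p$-curvature is, up to sign, the Frobenius pullback of the Kodaira--Spencer map.

In particular $\det\Con_i\cong\lambda_i^{-p}$, and we define
\begin{equation*}
\Ha_i:=\det\bigl(\Con_i\to\mathcal{V}/\Fil^i\bigr)\in H^0(C,\lambda_i^{p-1}).
\end{equation*}
By Mazur's theorem \cite[Theorem 8.26]{BO}, both filtrations on a smooth fibre are determined by crystalline Frobenius. It follows that $\Ha_i$ is non-zero there exactly when the Newton polygon passes through the vertex of the Hodge polygon with abscissa $\operatorname{rank}\Con_i$. By duality, $\Ha_i$ and $\Ha_{n+1-i}$ vanish at the same smooth fibres.

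\section{A Non-vanishing Theorem}
We fix the following data.
\begin{enumerate}
\item A split group $G$, equal to $\mathrm{SL}_d$, $\mathrm{Sp}_d$, or $\mathrm{SO}_d$ with $d$ odd, where $d\geq2$.
\item An element $A\in\g(K(C))$ such that $\partial-A$ is quasi-unipotent and has monodromy Zariski dense in $G$.
\item A representation $E$ of $G$, and a smooth, geometrically irreducible, $G$-stable subvariety $X$ of the space of lines in $E$, closed and of dimension $s\geq1$.
\end{enumerate}
We consider only primes at which $\Psi\neq0$.

\begin{defi}
A map $\gamma=[w]:C\to X$ over $k$ is \emph{admissible} if the line $Lw$ is horizontal and the $G(\overline{L})$-orbit of $[w]$ is dense in $X_{\overline{L}}$.
\end{defi}

Let $k[X]=\bigoplus_N k[X]_N$ be the homogeneous coordinate ring. The connection $\nabla$ is a derivation of $L\otimes k[X]$. If $\nabla w=aw$ and $P$ has degree $N$, then
\begin{equation}\label{for_Leibniz}
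\partial(P(w))=(\nabla P)(w)+Na\,P(w).
\end{equation}
Fix an effective divisor $\Delta$ on $C$ over $K$, of degree greater than twice the genus, whose support contains the zeros and poles of $dt$ and the poles of $A$. If its multiplicities are large enough, then
\begin{equation}\label{for_Growth}
\nabla\bigl(H^0(C,b\Delta)\otimes k[X]_N\bigr)\subset H^0(C,(b+1)\Delta)\otimes k[X]_N\qquad(b\geq0).
\end{equation}
For $m\geq1$, embed $C\times X$ by the Segre product of $|m\Delta|$ and the given embedding of $X$. Since $m\Delta$ is normally generated, the coordinate ring has graded pieces
\begin{equation*}
R_{m,N}:=H^0(C,mN\Delta)\otimes k[X]_N .
\end{equation*}
Write $\deg_m$ for degrees in this embedding. For $N\geq1$ we have
\begin{equation}\label{for_Dim}
\dim R_{m,N}\geq mN^{s+1}/s!\qquad\text{and}\qquad\deg_m(C\times X)=O(m).
\end{equation}
Let $H$ be the hyperplane class of $X$. If an integral subvariety $V\subset C\times X$ dominates $C$, with generic fibre $V_L$ of dimension $e$, then
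\begin{equation}\label{for_Deg}
\deg_mV=V\cdot H^{e+1}+(e+1)\,m\deg\Delta\,\deg V_L\geq m .
\end{equation}

\begin{theorem}\label{thm_Nonvanishing}
There are constants $c>0$ and $m_0$ with the following property. If $\gamma=[w]$ is admissible, $m\geq m_0$ and $mN^s\leq cp$, then $P(w)\neq0$ for every non-zero $P\in R_{m,N}$.
\end{theorem}

We first show that horizontal objects of small degree are invariant under $G$.

\begin{lemma}\label{lem_Line}
There is $c>0$ with the following property. Let $Q$ be a non-zero form on a direct sum of at most $s+1$ copies of $E^\vee$, with coefficients in $L$. Suppose that $LQ$ is horizontal, and that the degree and height of $Q$ are at most $cp$. Then $G(\overline L)$ fixes $Q$.
\end{lemma}

\begin{proof}
Let $\mathfrak{s}=\{\xi\in\g(L):\xi Q\in LQ\}$. If $\xi Q=bQ$, then
\begin{equation*}
(\nabla\xi)Q=\nabla(\xi Q)-\xi\nabla Q=(\partial b)Q,
\end{equation*}
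so $\mathfrak{s}$ is horizontal for the adjoint connection. It is non-zero, since it contains $\Psi$.

The space $\mathfrak{s}$ is the kernel of $\xi\mapsto\xi Q\wedge Q$. This map has a matrix with $\dim\g$ columns, whose entries are quadratic forms over $k$ in the coefficients of $Q$. Taking minors of a basis of its rows gives $h(\mathfrak{s})\leq2h(Q)\dim\g$. The adjoint connection is quasi-unipotent, and it is irreducible because $\g$ is simple in characteristic zero. For small $c$, Lemma \ref{lem_Gap} therefore gives $\mathfrak{s}=\g(L)$.

Let $u(z)$ be a root subgroup of $G$, with tangent vector $\xi$. As $\xi$ acts nilpotently and preserves $LQ$, it kills $Q$. So the polynomial $z\mapsto u(z)Q$ has derivative $u(z)\xi Q=0$. Its degree is $O(\deg Q)$, which is less than $p$ for small $c$. Hence it is constant. The root subgroups generate $G(\overline L)$.
\end{proof}

\begin{prop}\label{prop_Invariant}
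There is $c>0$ with the following property. Let $V\subset C\times X$ be an integral subvariety dominating $C$, with $\deg_mV\leq cp$ for some $m\geq1$. If the homogeneous ideal of $V_L$ is stable under $\nabla$, then $V_L(\overline L)$ is stable under $G(\overline L)$.
\end{prop}

\begin{proof}
Let $e=\dim V_L$. Let $y$ denote coordinates on $E$, and $u_0,\dots,u_e$ coordinates on $e+1$ copies of $E^\vee$. Let $\mathfrak{a}\subset L[y,u]$ be generated by the ideal of $V_L$ and the pairings $\langle u_j,y\rangle$. The pairings are killed by $\nabla$, so $\mathfrak{a}$ is stable. The elimination ideal
\begin{equation*}
\{R\in L[u]: \text{there is } b \text{ with } y_i^bR\in\mathfrak{a}\text{ for all }i\}
\end{equation*}
is generated by an irreducible multihomogeneous form $Q$, the Chow form of $V_L$. This ideal is also stable, because
\begin{equation*}
y_i^{b+1}\nabla R=\nabla(y_i^{b+1}R)-(b+1)(\nabla y_i)\,y_i^bR .
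\end{equation*}
Since $\nabla$ preserves degrees, $\nabla Q\in LQ$.

The closure of $\{Q=0\}$ in $C\times\PP(E^\vee)^{e+1}$ is the image of the incidence variety over $V$. Its multidegrees are at most those of the pushforward of that variety. This gives $\deg_{u_j}Q\leq\deg V_L$ and $h(Q)\leq V\cdot H^{e+1}$. By (\ref{for_Deg}), the total degree and height of $Q$ are at most $\deg_mV$. So $G(\overline L)$ fixes $Q$, by Lemma \ref{lem_Line}.

A point lies in $V_L(\overline L)$ exactly when $Q$ vanishes on every $(e+1)$-tuple of hyperplanes through it. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_N onvanishing}]
Let $J$ be a large constant, chosen below, and let $m_0=sJ$. We may assume $p>J$. Suppose the conclusion fails for some $m$ and $N$. Keeping $m$ fixed, decrease $N$ until it is the least integer for which a non-zero $P\in R_{m,N}$ has $P(w)=0$. Then $N\geq1$, and still $mN^s\leq cp$. By (\ref{for_Leibniz}), $(\nabla^jP)(w)=0$ for all $j$.

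For $0\leq i\leq s$, let $Z_i\subset X_L$ be the subscheme defined by the $\nabla^jP$ with $j\leq iJ$. The local dimensions of the $Z_i$ at $[w]$ are non-increasing and lie between $0$ and $s-1$. Two consecutive ones must agree. So for some $i<s$ there is a common irreducible component $V_L$ of $Z_i$ and $Z_{i+1}$ containing $[w]$. Let $V$ be its closure in $C\times X$, let $r$ be its codimension, and let $\mu$ be the length of $Z_i$ at its generic point. Here $1\leq r\leq s$.

By (\ref{for_Growth}) and $sJ\leq m$, the products of the equations of $Z_i$ with elements of $k[X]_N$ lie in $R_{m,2N}$. Proposition \ref{prop_Bezout} and (\ref{for_Dim}) give
\begin{equation}\label{for_Bez}
\mu\deg_mV\leq C_1mN^r,
\end{equation}
with $C_1$ independent of $J$.

Choose $c$ so small that Proposition \ref{prop_Invariant} applies to varieties of degree at most $C_1cp$. The variety $V_L$ is a proper subvariety of $X_L$ containing a point with dense orbit, so it is not $G$-stable. Hence its ideal is not stable under $\nabla$.

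The derivation $\nabla$ acts on the local ring of $X_L$ along $V_L$. Let $\mathfrak{m}$ be the maximal ideal and $\mathfrak{b}$ the ideal of $Z_i$ in this ring. We have just shown that there is $z\in\mathfrak{m}$ with $\nabla z$ a unit. Since $V_L\subset Z_{i+1}$, the Leibniz rule gives $\nabla^j\mathfrak{b}\subset\mathfrak{m}$ for $j\leq J$. Now $z^\mu\in\mathfrak{b}$, and
\begin{equation*}
\nabla^\mu(z^\mu)\equiv\mu!\,(\nabla z)^\mu\pmod{\mathfrak{m}}.
\end{equation*}
If $\mu\leq J<p$, the right side is a unit, which is impossible. Thus $\mu>J$, and (\ref{for_Bez}) yields $\deg_mV\leq C_1mN^r/J$.

Choose $J>2^{s+1}s!\,C_1$. As $\deg_mV\geq m$, we must have $N\geq2$. By Proposition \ref{prop_Hilbert}, the number of conditions that $V$ imposes on $R_{m,N-1}$ is at most
\begin{equation*}
N^{s+1-r}\deg_mV\leq\frac{C_1mN^{s+1}}{J}<\frac{m(N-1)^{s+1}}{s!}\leq\dim R_{m,N-1}.
\end{equation*}
So a non-zero element of $R_{m,N-1}$ vanishes on $V$, and hence at $w$. This contradicts the minimality of $N$.
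\end{proof}

\section{Framework for Unlikely Intersections}
We keep the data and hypotheses of Section 3. The graph of a map $C\to X$ of degree about $p$ meets a fixed ample divisor in about $p$ points. If the map is admissible, it meets a fixed subvariety of higher codimension far less often.

\begin{theorem}\label{thm_Frame}
Let $Y\subset C\times X$ be a closed subset defined over $K$, of codimension at least $r\geq2$, and let $B>0$. For every admissible $\gamma=[w]$ with $h(w)\leq Bp$,
\begin{equation*}
\#\{x\in C(\Fbar):(x,\gamma(x))\in Y\}=O_{Y,B}\bigl(p^{\,s/(s+r-1)}\bigr).
\end{equation*}
\end{theorem}

This implies Theorem \ref{thm_Geom}, together with the following description of Newton polygons.

\begin{cor}\label{cor_CY}
In Theorem \ref{thm_Geom}, suppose that $n=3$ and $h^{3,0}=h^{2,1}=1$. Among the smooth fibres over $\Fbar$,
\begin{enumerate}
\item $p\deg\lambda_1+O(p^{4/5})$ have Frobenius slopes $\frac12,\frac12,\frac52,\frac52$;
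\item $p\deg\lambda_2+O(p^{4/5})$ have Frobenius slopes $0,\frac32,\frac32,3$; and
\item all but $O(p^{4/5})$ of the others are ordinary.
\end{enumerate}
In particular, $O(p^{4/5})$ fibres are supersingular.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm_Frame}]
We may assume $r\leq s+1$, since otherwise $Y$ is empty. Let $c\leq1$ be as in Theorem \ref{thm_Nonvanishing}. For a small constant $\epsilon\in(0,1)$, put
\begin{equation*}
N=\bigl\lfloor(cp)^{1/(s+r-1)}\bigr\rfloor,\qquad m=N^{r-1},\qquad T=\lfloor\epsilon N^r\rfloor .
\end{equation*}
Then $m\geq m_0$, $mN^s\leq cp$ and $T\leq mN\leq p$.

We seek a non-zero $P\in R_{m,N}$ such that $\nabla^jP$ vanishes on $Y$ for $0\leq j<T$. By (\ref{for_Growth}), each $\nabla^jP$ may be regarded as an element of $R_{2m,N}$. The reduction of $Y$ has $O(1)$ components. Each has dimension at most $s+1-r$, and its degree $\deg_{2m}$ is $O(m)$. By Proposition \ref{prop_Hilbert}, the total number of linear conditions on $P$ is
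\begin{equation*}
O\bigl(TmN^{s+1-r}\bigr)=O\bigl(\epsilon mN^{s+1}\bigr).
\end{equation*}
By (\ref{for_Dim}), such a $P$ exists once $\epsilon$ is small enough.

The restriction of $P$ to the graph of $\gamma$ is a section of a line bundle on $C$ of degree
\begin{equation*}
mN\deg\Delta+Nh(w)=O(Np).
\end{equation*}
By Theorem \ref{thm_Nonvanishing}, this section is not zero.

Suppose that $(x,\gamma(x))\in Y$ and that $x$ is outside the support of $\Delta$. Scale $w$ so that $\ord_xw=0$. Then $\nabla w=aw$ with $a$ regular at $x$. By (\ref{for_Leibniz}), $\partial^j(P(w))$ is a linear combination of the $(\nabla^iP)(w)$ with $i\leq j$, with coefficients regular at $x$. It therefore vanishes at $x$ for $j<T$. Since $t-t(x)$ is a local parameter and $T\leq p$, we get $\ord_xP(w)\geq T$.

The number of such $x$ is consequently $O(Np/T)=O(p/N^{r-1})$, which is the stated bound. The support of $\Delta$ contributes $O(1)$ more.
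\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Geom}]
Choose a symplectic basis of the generic fibre of $\mathcal{V}$. The Gauss--Manin connection becomes $\partial-A$ with $A\in\mathfrak{sp}_{2g}(K(C))$, and it is quasi-unipotent \cite{Ka1}. The Lagrangian $\Fil^{(n+1)/2}$ is not horizontal, by irreducibility. So the Kodaira--Spencer map is non-zero in characteristic zero, hence also modulo large $p$. Thus $\Psi\neq0$, and Section 3 applies with $G=\mathrm{Sp}_{2g}$.

For $i\in I$, let $X_i$ be the Grassmannian of isotropic subspaces of dimension $\operatorname{rank}\Con_i$, in its Pl\"ucker embedding. It is homogeneous under $G$, and its Picard group is generated by $\mathcal{O}(1)$. In characteristic zero its linear span is an irreducible representation $E_i$ of dimension greater than one. The subbundle $\Con_i$ defines an admissible map $[w_i]:C\to X_i$, with
\begin{equation*}
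h(w_i)=p\deg\lambda_i+O(1).
\end{equation*}
After trivialising $\lambda_i$ generically, projection to $\det(\mathcal{V}/\Fil^i)$ is a non-zero linear form $\ell_i$ on $E_i\otimes K(C)$. The order of $\Ha_i$ at $x$ equals $\ord_x\ell_i(w_i)-\ord_xw_i$ outside a fixed finite set, and differs from it by $O(1)$ on that set. By Lemma \ref{lem_Order}, $\Ha_i$ is non-zero and all its zeros have multiplicity $O(1)$.

We next bound the number of multiple zeros. The divisor $\ell_i=0$ on $X_i$ over $K(C)$ is geometrically integral, since its class generates the Picard group. If $\nabla\ell_i$ vanished on it, then $\nabla\ell_i$ would be a multiple of $\ell_i$. This would give a horizontal line in $E_i^\vee\otimes K(C)$, contrary to irreducibility. So the closure $Y_i\subset C\times X_i$ of the locus $\ell_i=\nabla\ell_i=0$ in the generic fibre has codimension at least two. By (\ref{for_Leibniz}), all but $O(1)$ multiple zeros $x$ of $\Ha_i$ satisfy $(x,[w_i](x))\in Y_i$. Every flag variety of $G$ has dimension at most $g^2$, so Theorem \ref{thm_Frame} shows that there are $O(p^{1-\delta})$ multiple zeros.

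The section $\Ha_i$ has $(p-1)\deg\lambda_i$ zeros counted with multiplicity, and there are $O(1)$ singular fibres. Hence
\begin{equation}\label{for_Simple}
\#\{\text{simple zeros of }\Ha_i\text{ at smooth fibres}\}=p\deg\lambda_i+O(p^{1-\delta}).
\end{equation}

Finally, let $i<j$ lie in $I$, and let $X_{ij}\subset X_i\times X_j$ be the variety of two-step isotropic flags, in its Segre embedding. The pair $\Con_i\subset\Con_j$ defines an admissible map to $X_{ij}$ of height $O(p)$. The two projections of $X_{ij}$ are smooth with connected fibres, so the divisors $\ell_i=0$ and $\ell_j=0$ on it are geometrically integral. They have different classes, and therefore meet in codimension at least two. By Theorem \ref{thm_Frame}, $\Ha_i$ and $\Ha_j$ have $O(p^{1-\delta})$ common zeros. Summing (\ref{for_Simple}) over $i\in I$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_CY}]
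Here $g=2$ and $I=\{1,2\}$. The Hodge polygon has vertices $(0,0)$, $(1,0)$, $(2,1)$, $(3,3)$ and $(4,6)$. The Newton polygon is symmetric, lies on or above it, and has integral break points. If $\Ha_1$ alone vanishes, it passes through $(2,1)$ but not $(1,0)$, which forces the slopes in (1). If $\Ha_2$ alone vanishes, it passes through $(1,0)$ but not $(2,1)$, which forces those in (2). Now use (\ref{for_Simple}) and the bound for common zeros.
\end{proof}

\section{Proof of Theorem \ref{thm_Main}}
Write $F_p=F_p(\alpha;t)$ and $\theta=t\,d/dt$, and let
\begin{equation*}
\mathcal{L}:=\theta^d-t\prod_{i=1}^d(\theta+\alpha_i).
\end{equation*}
Let $A_j=\prod_i(\alpha_i)_j/j!^d$. Then $\mathcal{L}$ sends $\sum_{j<p}A_jt^j$ to $-p^dA_pt^p$, and $A_p$ is $p$-integral. So $\mathcal{L}F_p=0$. The operator $\mathcal{L}$ has regular singularities at $0,1,\infty$, with rational exponents. Two lemmas will reduce the theorem to Theorem \ref{thm_Frame}.

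\begin{lemma}\label{lem_Mult}
Every zero $t\neq1$ of $F_p$ has multiplicity less than $d$. If $\alpha$ is stable under $a\mapsto1-a$, the same holds at $t=1$.
\end{lemma}

\begin{lemma}\label{lem_Group}
Let $d\geq3$, with $\alpha$ as in Theorem \ref{thm_Main}. The identity component $G$ of the Zariski closure of the monodromy group of $\mathcal{L}$ is $\mathrm{SL}_d$, $\mathrm{Sp}_d$, or $\mathrm{SO}_d$ with $d\geq5$ odd. The $p$-curvature of $\mathcal{L}$ is non-zero for large $p$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_Mult}]
We have $F_p(0)=1$. The multiplicity $e$ of a zero is less than $p$, and it is a root of the indicial polynomial modulo $p$. Away from $0$ and $1$ these roots are $0,\dots,d-1$. At $1$ they are $0,\dots,d-2$ and $d-1-\sum_i\alpha_i$.

Under the symmetry assumption the last root is $d/2-1$. Also $\deg F_p\leq(p-1)/2$, because the least residues of $-a$ and $a-1$ add up to $p-1$. If $d$ is even, the last root gives $e=d/2-1$. If $d$ is odd, it would give $e=(p+d-2)/2>\deg F_p$, which is impossible.
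\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_Group}]
As no $\alpha_i$ is an integer, the monodromy representation is irreducible \cite{BH}, and so its restriction to $G$ is semisimple. The monodromy at $0$ is unipotent with a single Jordan block, and it lies in $G$. Hence $G$ acts irreducibly. In particular the monodromy group is primitive and is infinite modulo scalars. Its determinant has finite order. The classification of Beukers and Heckman \cite[\S6]{BH} now gives $G=\mathrm{SL}_d$, $\mathrm{Sp}_d$ or $\mathrm{SO}_d$. An orthogonal group in even dimension contains no unipotent element with a single Jordan block.

If $G=\mathrm{SO}_3$, then the monodromy preserves a quadratic form up to a character. This character is trivial at $0$, where the monodromy is unipotent. It is trivial at $1$, where the monodromy fixes a plane pointwise, since a plane cannot be totally isotropic. So the representation is self-dual. The eigenvalues at $\infty$ then show that $\alpha$ is a permutation of $(\frac12,a,1-a)$, which was excluded.

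Finally, write $\mathcal{L}$ as a companion system $\theta y=M(t)y$. Then $M$ is regular at $0$, and $M(0)$ is a non-zero nilpotent matrix. In characteristic $p$,
\begin{equation*}
t^p\Psi=(\theta-M)^p-(\theta-M).
\end{equation*}
For $p\geq d$, its value at $t=0$ is $M(0)-M(0)^p=M(0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Main}]
We may take $p$ large. The case $d=2$ follows from Lemma \ref{lem_Mult}, so let $d\geq3$.

Pass to a finite cover $C\to\PP^1$, over a number field, on which the monodromy lies in $G$. It is still Zariski dense in $G$. Since the singularities are regular, the horizontal volume form or bilinear form defining $G$ is algebraic. After a further finite cover, there is $U\in\mathrm{GL}_d(K(C))$ which puts this form in standard split shape. This change of basis transforms the companion system into $\partial-A$ with $A\in\g(K(C))$. For large $p$ the cover is separable, so the $p$-curvature remains non-zero. The vector
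\begin{equation*}
w=U\cdot(F_p,\theta F_p,\dots,\theta^{d-1}F_p)^{\mathsf T}
\end{equation*}
is non-zero and horizontal, and $h(w)=O(p)$.

If $G=\mathrm{SO}_d$ and $w$ is isotropic, let $X\subset\PP^{d-1}$ be the quadric of isotropic lines. In every other case let $X=\PP^{d-1}$. The orbit of $[w]$ is dense in $X$, so $[w]$ is admissible. There are at most two choices of $X$, both defined over $K$.

Let $Y\subset C\times X$ be the closure of the locus in the generic fibre where the first two coordinates of $U^{-1}y$ vanish. It has codimension two. This is clear for $\PP^{d-1}$. For the quadric it holds because $d-2>(d-1)/2$, so that a vector subspace of codimension two cannot be totally isotropic.

Apart from $O(1)$ exceptions, a point $x\in C(k)$ above a multiple zero of $F_p$ satisfies $(x,[w](x))\in Y$. Theorem \ref{thm_Frame}, with $r=2$ and $s\leq d-1$, shows that there are $O(p^{1-1/d})$ multiple zeros. When $\alpha$ is stable under $a\mapsto1-a$, each has multiplicity less than $d$, by Lemma \ref{lem_Mult}. The count of distinct zeros follows.
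\end{proof}

\end{document}
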